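\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}
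\DeclareMathOperator{\End}{End}

\title[Elliptic curves of prime conductor]{Elliptic Curves of Prime Conductor over Number Fields and Applications to Bianchi Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over every number field $K$, infinitely many primes of residue degree one are conductors of elliptic curves. The proof rests on a trilinear estimate which shows that $a^2-dc^6$ represents infinitely many prime ideals of $K$. As an application, every imaginary quadratic field has genuine rational Bianchi newforms of weight $2$ at infinitely many prime levels. For every quadratic discriminant $D$, we also obtain paramodular abelian surfaces of conductor $D^2p$ for infinitely many primes $p$.
\end{abstract}

\maketitle

\section{\bf Introduction}

The computations of Bianchi modular forms surveyed in~\cite{Sen} suggest the following statement.

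\begin{conj}\label{conj}
Let $K$ be an imaginary quadratic field. Then there are infinitely many primes $\p$ of residue degree one such that $H^1_{cusp}(\Gamma_0(\p),\C)\neq0$.
\end{conj}

For $K=\Q(i)$, Finis, Grunewald and Tirao~\cite{FGT} ask whether the sum of the first Betti numbers over the primes of norm at most $x$ is asymptotic to a multiple of $x^{5/6}/\log x$. They point out that functoriality gives no lower bound. Indeed, a newform of level $\Gamma_0(\p)$ is necessarily \emph{genuine}: it is neither CM nor a twist of a base change. Forms which are not base changes are the input for the theta lift of Berger, Demb\'el\'e, Pacetti and \c{S}eng\"un~\cite{BDPS}, which produces cases of the Paramodularity Conjecture~\cite{BK}.

After the modularity theorems of~\cite{CN,OAI}, a natural way to attack Conjecture~\ref{conj} is to construct elliptic curves of conductor $\p$. The closest results we know in the literature concern $K=\Q$, where the expected count goes back to Brumer and McGuinness~\cite{BM}. Howe and Joshi~\cite{HJ} obtain almost prime conductors. Merikoski~\cite{Me3} obtains prime values of $4A^3+27B^2$, assuming a conjecture on Hecke eigenvalues along binary cubic forms. Curves over $\Q$ cannot help with Conjecture~\ref{conj}, since their conductors over $K$ are stable under conjugation.

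This paper has two aims. First, we show that for every number field $K$ there is a constant $B$ such that, for large $x$, at least $x^{2/3}(\log x)^{-B}$ primes of degree one and norm at most $x$ are conductors of elliptic curves over $K$. More generally, one can prescribe the curve approximately at finitely many finite places, and allow exactly one further bad prime (Theorem~\ref{thm:curves}).

Second, we prove Conjecture~\ref{conj} for every $K$, with the same lower bound and with rational newforms (Theorem~\ref{thm:bianchi}). The lifts of~\cite{BDPS,JLR} then give paramodular abelian surfaces of conductor $D^2p$ (Theorem~\ref{thm:para}).

We use the curves $y^2=x^3+Ac^2x+a$, whose discriminant is a constant multiple of a norm form $a^2-dc^6$. Such sequences are too sparse for the bilinear method which Friedlander and Iwaniec~\cite{FI} applied to $a^2+b^4$; see the discussion in~\cite{Me1}. We estimate trilinear sums instead. The factorisation of $c$ reduces the problem to correlations of the coefficients, along many lattices, with a few fixed but unknown functions. A third variable then shows that all such correlations are small.

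Several ingredients are borrowed. The linear estimate follows Fouvry and Iwaniec~\cite{FoI}. The reduction to a determinant equation is that of~\cite{FI}; see also~\cite{Me2}. The large sieve for vectors with a common denominator comes from Heath-Brown~\cite{HB}. Densely divisible moduli, and the device of keeping a large factor of the modulus outside Cauchy's inequality, are as in~\cite{Zh,Pol}. We use a short prime variable in a mean value in the manner of~\cite{MR}. Describing a sieve by measures on a simplex is in the spirit of~\cite{FM}.

Sections~\ref{sec:lattices} and~\ref{sec:sieve} contain the background on lattices and on the sequence to be sifted. We prove the trilinear estimate in Section~\ref{sec:trilinear}, and produce primes in Section~\ref{sec:primes}. The applications are in Section~\ref{sec:app}.

\section{\bf Background on $S$-integral lattices}\label{sec:lattices}

\subsection{Notation}
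Let $K$ be a number field of degree $n$, let $d\in K^\times$ be a non-square, and put $M=K(\sqrt d)$. Let $S$ be a finite set of finite places, containing those at which $2d$ is not a unit. We take $S$ so large that the ring $\fo$ of $S$-integers and the ring $\fO=\fo[\sqrt d]$ are principal. A non-zero element of $\fo$ is \emph{inert} if all its prime factors are inert in $M$.

We identify $\fO$ with $\fo^2$ by writing $\xi=\re\xi+\im\xi\sqrt d$. The determinant of two vectors is then $[\xi,\eta]=\im(\bar\xi\eta)$. Put $\Nm\xi=\xi\bar\xi$. We call $\xi$ \emph{primitive} if no prime of $\fo$ divides it. Its prime factors are then split, and no two are conjugate. So $\xi$ is prime to every inert element, and its ideal divisors correspond bijectively to those of $\Nm\xi$.

The ring $\fo$ is a cocompact lattice in $K_S=\prod K_\sigma$, where $\sigma$ runs over $S$ and the infinite places. We fix a character $\psi$ of $K_S$ for which $\fo$ is self-dual, and the Haar measure giving $\fo$ covolume one. Let $|a|$ be the modulus of $a\in K_S$, so that $|a|=\#(\fo/a)$ for non-zero $a\in\fo$. With the usual absolute values $|\cdot|_\sigma$, put
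$$\|a\|_X=\max\Big(\max_{\sigma\mid\infty}X^{-1/n}|a|_\sigma,\ \max_{\sigma\in S}|a|_\sigma\Big).$$
For vectors and matrices we take the maximum over the entries. We call $a$ \emph{balanced} if $\|a\|_{|a|}\ll1$ and $\|a^{-1}\|_{1/|a|}\ll1$. We say that $\xi\in\fO$ has \emph{size} $X$ if $\|\xi\|_{\sqrt X}\ll1$ and $\|\xi^{-1}\|_{1/\sqrt X}\ll1$.

Let $x$ be large and $\ell=\log x$. We write $f\lesssim g$ if $f\ll\ell^Bg$ for some constant $B$, and $a\prec X$ if $\|a\|_X\lesssim1$. We say that $f$ is \emph{negligible} compared with $g$ if $f\ll_B\ell^{-B}g$ for every $B$. A \emph{parameter} is a large constant power of $\ell$. Parameters are chosen one after another. Until we say that one is fixed, the exponents implied by $\lesssim$ and $\prec$ do not depend on it.

A residue class modulo $q$ contains $\lesssim1+X/|q|$ elements $a\prec X$. By the unit theorem, every non-zero ideal of $\fo$ has a balanced generator, and has $\lesssim1$ generators $a\prec x^{O(1)}$. The same holds in $\fO$.

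\subsection{Lattices}
Let $h\in\fo$ be balanced, with $|h|\le x$. An \emph{$h$-lattice} is a submodule $\Lambda\subset\fo^2$ with $\fo^2/\Lambda\simeq\fo/h$. A vector $\xi$ which is divisible by no prime factor of $h$ lies in exactly one $h$-lattice, namely
$$\Lambda_h(\xi)=\fo\xi+h\fo^2=\{\eta:\ h\mid[\xi,\eta]\}.$$
Let $\cG(h,L)$ be the set of matrices $g$ such that $g\fo^2$ is an $h$-lattice, $\det g=h$ and $\|g\|_{\sqrt{|h|}}\le L$. A lattice with such a basis is called \emph{$L$-round}.

\begin{lem}\label{lem:lattice}
\begin{enumerate}
\item[(a)] There are $\lesssim|h|$ $h$-lattices, of which $\lesssim|h|/L^2$ are not $L$-round.
\item[(b)] Each contains $\lesssim1+X/|h|$ primitive vectors $\xi\prec\sqrt X$.
\item[(c)] Each has $\lesssim1$ bases $g\prec\sqrt{|h|}$ with $\det g=h$.
\end{enumerate}
In particular, if $X\gg|h|$, then $\Lambda_h(\xi)$ is $L$-round for all but $\lesssim X/L^2$ primitive vectors $\xi\prec\sqrt X$.
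\end{lem}

\begin{proof}
Define the height of a vector as the product of its local sup-norms over the places of $K_S$, normalised so that multiplication by $a$ multiplies it by $|a|$. Choose a non-zero $\xi_1\in\Lambda$ of least height $\lambda$. Minkowski's theorem gives $\lambda\ll\sqrt{|h|}$. After multiplication by a unit, $\|\xi_1\|_\lambda\ll1$. Complete $\xi_1$ to a basis with $[\xi_1,\xi_2]=h$. Reducing $\xi_2$ modulo $\fo\xi_1$, we get $\|\xi_2\|_{|h|/\lambda}\ll1$.

Write $\xi_1=e\xi_0$ with $\xi_0$ primitive. Then $e\mid h$. There are $|e|$ submodules of determinant $h$ which meet $K\xi_0$ in $\fo e\xi_0$, and there are $O(Y^2)$ lines spanned by primitive vectors of height at most $Y$. So the number of $h$-lattices with $\lambda\le Y$ is $\ll Y^2\sum_{e\mid h}|e|^{-1}\lesssim Y^2$. This proves (a).

If $a_1\xi_1+a_2\xi_2\prec\sqrt X$, then $a_1\prec\sqrt X/\lambda$ and $a_2\prec\lambda\sqrt X/|h|$. There are $\lesssim X/|h|$ such vectors with $a_2\ne0$. If $a_2=0$ and the vector is primitive, then $a_1$ is a unit. This proves (b). For (c), any two such bases satisfy $g^{-1}g'\prec1$.
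\end{proof}

\subsection{Two inequalities}
We use the large sieve in the following standard form. Suppose that a finite family of points $\theta\in K_S^k/\fo^k$ has at most $m_0$ members in any translate of $\{\|\cdot\|_{1/X}\le1\}$, where $X\ge1$. Then
\begin{equation}\label{eq:LS}
\sum_\theta\Big|\sum_{z\in\fo^k,\ z\prec X}\alpha_z\psi(\theta\cdot z)\Big|^2\lesssim m_0X^k\sum_z|\alpha_z|^2.
\end{equation}
It follows from duality and Poisson summation, using a majorant with compactly supported Fourier transform.

\begin{lem}\label{lem:spectral}
Let $Y$ be a fixed parameter. Let $\bM$ be a matrix with $\bM\bM^*=\bD+\bK$, where $\bD$ and $\bK$ are Hermitian. Suppose that $\bD$ has operator norm at most $\lambda^2/2Y$, and that $\bK$ has Hilbert--Schmidt norm $\|\bK\|_{HS}\lesssim\lambda^2$. Then there are $\lesssim1$ unit vectors $\varphi_i$ such that, for all $F$,
$$\|\bM F\|_2\le\lambda Y^{-1/2}\|F\|_2+\ell^{O(1)}\lambda\sum_i|\langle F,\varphi_i\rangle|.$$
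\end{lem}

\begin{proof}
The number of eigenvalues of $\bM\bM^*$ above $\lambda^2/Y$ is at most the number of eigenvalues of $\bK$ above $\lambda^2/2Y$, which is $\lesssim1$. All of them are $\lesssim\lambda^2$. Take the corresponding singular vectors of $\bM$.
\end{proof}

\section{\bf Background on the sieve}\label{sec:sieve}

\subsection{The sequence}
Fix a large integer $J$, and put $C=x^{1/6}$.

\begin{lem}\label{lem:sets}
There are numbers $P_0$ and $P$, with $C^{1/J}\ll P_0\ll C^{3/J}$ and $P_0P^J=C$, and sets $\mathcal{C}_0$ and $\cP$ of balanced inert elements, such that:
\begin{enumerate}
\item[(a)] $\cP$ consists of $\gg P/\ell$ non-associate primes with $|p|\asymp P$;
\item[(b)] $\mathcal{C}_0$ has $\gtrsim P_0$ elements $c_0$, each of norm $\asymp P_0$, and each with a divisor of norm $\asymp X$ for every $1\le X\le P_0$;
\item[(c)] every product $c=c_0p_1\cdots p_J$, with $c_0\in\mathcal{C}_0$ and $p_i\in\cP$, is a square in $K_S$.
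\end{enumerate}
\end{lem}

\begin{proof}
Put $\lambda=3/2$. For $i\ge i_0$, the sum of $1/|q|$ over the inert primes with $\lambda^i<\log|q|\le\lambda^{i+1}$ exceeds $1/10$. Let $q_*$ be a fixed power of an inert prime with $\log|q_*|\ge2\lambda^{i_0}$. Let $k$ be least with $2\lambda^k\ge(\log C)/J$.

Consider the products $c_0=q_*\prod_{i_0\le i<k}q_i$, with $q_i$ in the $i$-th range. The factors preceding $q_i$ have logarithmic norm at least $2\lambda^i\ge\log|q_i|$. By induction, consecutive norms of divisors of $c_0$ have bounded ratio. Moreover $C^{1/J}\le|c_0|\ll C^{3/J}$ and $\sum1/|c_0|\gg10^{-k}\gtrsim1$. A suitable dyadic range gives (b), and Chebotarev's theorem gives (a).

Passing to subsets, we may assume that $\mathcal{C}_0$ and $\cP$ each lie in one square class of $K_S^\times$. The group $K_S^\times/\fo^\times(K_S^\times)^2$ is a finite quotient of the id\`ele class group. Every class on which the character of $M/K$ equals $-1$ contains an inert prime, and these classes generate the group. So (c) holds after multiplying $\mathcal{C}_0$ by one of finitely many inert elements.
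\end{proof}

From now on, sums over $c$ are sums over the tuples $(c_0,p_1,\dots,p_J)$. Each value of $c^3$ arises $O(1)$ times. Fix a non-zero smooth function $\Phi\ge0$ on $K_S$, compactly supported in the set where $t^2-d$ is invertible. For primitive $\pi\in\fO$, put
$$\rho(\pi)=\sum_{c:\ c^3=\im\pi}\Phi(\re\pi/c^3),$$
and put $\rho(\pi)=0$ otherwise. This is a bounded function supported on elements of size $x$. Set
$$\rho_0=\int\Phi\cdot\sum_c|c|^3\sum_{e\mid c}\frac{\mu(e)}{|e|},\qquad\text{so that}\qquad x^{2/3}\lesssim\rho_0\ll x^{2/3}.$$
Let $\sg(q)=2^{\omega(q)}/|q|$ if $q$ is a product of split primes, and $\sg(q)=0$ otherwise. Sums over moduli and divisors run over ideals, each represented by a balanced generator.

\subsection{The level of distribution}
\begin{lem}\label{lem:typeI}
For every small $\eps>0$,
$$\sum_{|q|\le x^{2/3-\eps}}\Big|\sum_{q\mid\Nm\pi}\rho(\pi)-\sg(q)\rho_0\Big|\ll x^{2/3-\eps/3}.$$
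\end{lem}

\begin{proof}
We may assume that $q$ is a product of split primes, with $|q|\asymp D$. Let $\eta>0$ be small. We have $q\mid a^2-dc^6$ if and only if $a\equiv\nu c^3\bmod q$ for some root $\nu^2\equiv d\bmod q$, and $\nu$ is unique. Detect $(a,c)=1$ by M\"obius inversion, and apply Poisson summation in $a$. The zero frequency gives $\sg(q)\rho_0$. The remainder is
$$\sum_\nu\sum_{m\ne0}\alpha_m\frac{\widehat\Phi(m/q)}{|q|}\psi(m\nu/q),\qquad\alpha_m=\sum_c\sum_{e\mid c,\ (c^3/e)\mid m}\mu(e)\frac{|c|^3}{|e|}.$$
We may truncate to $m\prec Dx^\eta$. Since $c^2\mid m$, the divisor bound gives $\sum|\alpha_m|^2\ll x^{O(\eta)}DC^4$. We separate $m$ from $q$ by writing
$$|q|^{-1}\widehat\Phi(m/q)=\int\Phi(qs)\psi(-ms)\,ds.$$
Here $s$ lies in a set of measure $O(1/D)$ which is independent of $q$.

Fix $(q,\nu)$, and suppose that $\|\nu/q-\nu'/q'\|_{1/D}\ll1$. Then $k=\nu q'-\nu'q$ satisfies $k^2=dq^2+dq'^2+jqq'$ for some $j\in\fo$ with $\|j\|_1\ll1$. Thus
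$$4dk^2-(2dq'+jq)^2=(4d^2-j^2)q^2.$$
As $d$ is not a square, this has $O(x^\eta)$ solutions $(k,q')$ in our range, by the divisor bound in $M$. They determine $\nu'$. So~\eqref{eq:LS} applies to the points $\nu/q$ with $m_0\ll x^\eta$. By Cauchy's inequality, the total remainder is
$$\ll x^{O(\eta)}D^{-1}D^{1/2}(D\cdot DC^4)^{1/2}=x^{1/3+O(\eta)}D^{1/2}.\qedhere$$
\end{proof}

\begin{lem}\label{lem:squares}
Fix $\delta>0$. The sum of $\rho(\pi)$ over the $\pi$ such that $p^2\mid\Nm\pi$ for some prime with $|p|>x^\delta$ is negligible compared with $x^{2/3}$.
\end{lem}

\begin{proof}
For $|p|\le x^{3/10}$, use Lemma~\ref{lem:typeI}. Otherwise $a^2-mp^2=dc^6$, with $m$ balanced and $|m|\ll x^{2/5}$. For given $m$ and $c$, the divisor bound in $K(\sqrt m)$ leaves $O(x^\eta)$ pairs $(a,p)$. Finally, $2/5+1/6<2/3$.
\end{proof}

\subsection{Standard sieve estimates}
Call an ideal \emph{$z$-rough} if all its prime factors have norm greater than $z$. Half of the primes split, so
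$$\mathsf{V}(z):=\prod_{|p|\le z}(1-\sg(p))\sim\frac{\mathfrak{s}\,e^{-\gamma_0}}{\log z}$$
for some $\mathfrak{s}>0$, where $\gamma_0$ is Euler's constant. Put $\Xi=\mathfrak{s}\rho_0/\ell$.

For $z$-rough $q$, let $\mathsf{S}(q,z)$ be the sum of $\rho(\pi)$ over the $\pi$ whose norm is $z$-rough and divisible by $q$. Let $D$ be a fixed positive power of $x$. The fundamental lemma and the linear sieve upper bound~\cite[Chapters 6 and 12]{OdC} hold equally for prime ideals. They give
\begin{align}
\mathsf{S}(q,z)&=\sg(q)\rho_0\mathsf{V}(z)\big(1+O(e^{-\log D/\log z})\big)+r_q\qquad(z\le D),\label{eq:FL}\\
\mathsf{S}(q,D^{1/2})&\le(2+o(1))\,\sg(q)\,\Xi\,\ell/\log D+r'_q.\label{eq:UB}
\end{align}
By Lemma~\ref{lem:typeI}, the sum of $|r_q|+|r'_q|$ over $|q|\le x^{2/3-\eps}/D$ is $O(x^{2/3-\eps/4})$.

\subsection{The Siegel--Walfisz condition}\label{sec:SW}
Put $M_S=M\otimes_KK_S$. A \emph{cell} in $M_S^\times$ is a product of intervals at the real places, polar rectangles at the complex places, and cosets of groups $1+\mathfrak{P}^k$ at the finite places, where $\mathfrak{P}^k$ has norm $\ell^{O(1)}$.

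Let $\beta$ be supported on elements of size $V$. We say that $\beta$ satisfies (SW) if its sum over any cell and any residue class modulo $m\fO$, with $m\in\fo$ and $|m|\le\ell^{O(1)}$, is uniformly negligible compared with $V$. This property survives restriction to a cell.

We use Mitsui's form of the Siegel--Walfisz theorem~\cite{Mit}. It says that, when $V$ is at least a fixed power of $x$, the prime elements of size $V$ have their expected distribution among such cells and reduced classes, with an error which is negligible compared with $V$.

Put $z_0=\exp(\sqrt\ell)$, and call an element of $\fO$ \emph{good} if it is primitive and $z_0$-rough. By the fundamental lemma, good elements are equidistributed in the same sense. The ideals they generate have a density $\Theta\sim e^{-\gamma_0}/\log z_0$ per unit of norm.

\section{\bf The trilinear estimate}\label{sec:trilinear}

Let
$$\cT=\{(s,t):\ 1/3<s<t<1/2,\ s+3t>5/3\}.$$
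Let $\cT_\eps$ be the open subset where each of these four inequalities holds with margin greater than $\eps$.

\begin{thm}\label{thm:tri}
Let $\eps>0$, and let $J$ be large in terms of $\eps$. Let $(s,t)\in\cT_\eps$, and put $V=x^s$, $W=x^t$ and $U=x/VW$. Let $\beta_1,\beta_2,\alpha$ be bounded functions supported on good elements of sizes $U,V,W$ respectively. Assume that $\beta_1$ is supported on primes, and that $\beta_2$ satisfies {\rm(SW)}. Then
$$\sum_{u,v,w}\beta_1(u)\beta_2(v)\alpha(w)\rho(uvw)$$
is negligible compared with $x^{2/3}$.
\end{thm}

\begin{proof}
Put $N=UV$ and $\beta=\beta_1*\beta_2$. Since $U\ge x^{3\eps}$, the function $\beta$ is bounded. Its support is prime to every inert element. A product $uv$ is primitive unless $\bar u\mid v$, which happens $O(N/U)$ times. So Lemma~\ref{lem:lattice} gives, for inert $h$ with $|h|\ll N$,
\begin{equation}\label{eq:round}
\#\{\xi:\ \beta(\xi)\ne0,\ \Lambda_h(\xi)\text{ is not $L$-round}\}\lesssim N/L^2.
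\end{equation}

If $\im(uvw)$ is inert, then $uvw$ is automatically primitive. For given $c$ and $w$, the equation $[\bar w,\xi]=c^3$ has $\lesssim\sqrt{N/W}$ solutions $\xi$ of size $N$. So it has $\lesssim x^{2/3}$ solutions in all. We can therefore remove the weight $\Phi$ by splitting the variables into small cells. Renaming $\bar w$ as $w$, it remains to bound
$$\Sigma=\sum_c\sum_{[w,\xi]=c^3}\alpha(w)\beta(\xi).$$

Let $1\le E\le P_0$, and let $\mathcal{E}$ be a set of balanced inert elements of norm $\asymp E$. For $0\le j\le J$, let $\cH_j$ be the family of moduli
$$h=(e\,p_{j+1}\cdots p_J)^3,\qquad e\in\mathcal{E},\ p_i\in\cP.$$
Put $H_j=(EP^{J-j})^3$ and $T_j=N/H_j$. Consider the following statement, which is meant uniformly in $E$, $\mathcal{E}$ and the $\varphi_e$.

\medskip
\noindent$(D_j)$\quad \emph{For every fixed parameter $L$, and all functions $\varphi_e:\fo^2\to\C$ bounded by $1$, the sum
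$$\sum_{h\in\cH_j}\ \sum_{g\in\cG(h,L)}\Big|\sum_z\varphi_e(z)\beta(gz)\Big|$$
is negligible compared with $H_j^{1/3}N$.}

\medskip
It is essential that $\varphi_e$ does not depend on the $p_i$ or on $g$. If $(D_j)$ holds, then it holds also under the sole assumption $\|\varphi_e\|_2^2\le T_j$. Indeed, the part of $\varphi_e$ where $|\varphi_e|>Y$ has $\ell^1$-norm at most $T_j/Y$.

The proof has four steps:
\begin{enumerate}
\item[(a)] The bound for $\Sigma$ follows from $(D_{j_0})$, for a certain $j_0$.
\item[(b)] $(D_{j+1})$ implies $(D_j)$. This lets us move to a convenient index $j$.
\item[(c)] For that index, the non-periodic part of $\varphi_e$ is handled by the factorisation of $\beta$.
\item[(d)] The periodic part is handled by multiplicative characters.
\end{enumerate}
For a vector $y$, we write $y\approx X$ if its sup-norm is $X^{1/n}$ at each infinite place and $1$ at each place in $S$, up to factors $\ell^{O(1)}$.

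\medskip
(a) Let $Q$ be a parameter, put $R=Q\sqrt{N/W}$, and define $j_0$ by $P^{j_0}\le R<P^{j_0+1}$. For each $c_0$, choose a factorisation $c_0=b_0e$ into balanced elements with $|e|\asymp E:=P_0P^{j_0}/R$. Then $c^3=b^3h$, where $h\in\cH_{j_0}$ and $b=b_0p_1\cdots p_{j_0}$. The element $b$ has norm $\asymp R$, and runs over a family $\mathcal{B}_e$ which depends only on $e$. We have
$$H_{j_0}=(C/R)^3,\qquad T:=T_{j_0}=R^4/Q,\qquad T':=W/H_{j_0}=QR^2.$$

If $[w,\xi]=c^3$, then $\xi\in\Lambda_h(w)$. By Lemma~\ref{lem:lattice}, the terms where this lattice is not $L$-round contribute $\lesssim x^{2/3}/L^2$. Fix $L$, and choose one basis $g\in\cG(h,L)$ for each round lattice. The remaining terms are
$$\sum_h\sum_g\sum_{y,z}\alpha(gy)\,\bM_e(y,z)\,\beta(gz),\qquad\bM_e(y,z)=\#\{b\in\mathcal{B}_e:\ [y,z]=b^3\}.$$
Here $y\approx\sqrt{T'}$ is primitive, and $z\prec\sqrt T$.

Write $\bM_e\bM_e^*=\bD+\bK$, where $\bD$ consists of the entries with $[y_1,y_2]=0$. In that case $y_2$ is a unit multiple of $y_1$. The matrix $\bM_e$ has bounded entries, and its row sums are $\lesssim R\sqrt{T/T'}=R^2/Q$. Hence $\|\bD\|\lesssim R^2/Q$. Given a parameter $Y$, choose $Q$ so that $\|\bD\|\le R^2/2Y$, and fix both.

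\smallskip
\noindent{\bf Claim:} $\|\bK\|_{HS}^2\lesssim R^4$.

\smallskip
Suppose that $k=[y_1,y_2]\ne0$ and $[y_i,z]=b_i^3$. Then $b_2^3y_1-b_1^3y_2=-kz$. So $z$ is determined by the other data, and $(b_2^3,-b_1^3)$ lies in the module $\Gamma=\adj(y_1,y_2)\fo^2$, which has index $|k|\lesssim R^2$. The square of the norm counts configurations with a second pair $(b_3,b_4)$ of this kind.

Given $\Gamma$, there are $\lesssim1$ choices for $k$. Given also $b_1$ and $b_2$, the triple $(y_1,y_2,z)$ is determined up to $\mathrm{SL}_2(\fo)$. As $[y_1,z]$ is balanced of norm $\asymp\sqrt{TT'}$, two such triples in our ranges differ by a matrix $\prec1$. So it suffices to count the tuples $(b_1,\dots,b_4,\Gamma)$ such that $\Gamma$ contains $(b_2^3,-b_1^3)$ and $(b_4^3,-b_3^3)$.

Let $\Delta=(b_1b_4)^3-(b_2b_3)^3$ and $f=\gcd(b_1,\dots,b_4)$. If $\Delta\ne0$, then $\Gamma$ corresponds to a submodule of $\fo/f^3\oplus\fo/(\Delta f^{-3})$. There are at most $|f|^3\tau(\Delta)^2$ of these. Fixed moments of $\tau$ over the non-zero values of a polynomial on a box are $\lesssim1$, by the inequality of~\cite{Lan}. So these tuples number
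$$\lesssim\sum_{|f|\ll R}|f|^3\tau(f^6)^2(R/|f|)^4\lesssim R^4.$$
If $\Delta=0$, then $b_1b_4=\zeta b_2b_3$ with $\zeta^3=1$. Counting as in Lemma~\ref{lem:lattice}(a), the number of possible $\Gamma$ is $\lesssim\sum_{r\mid b_1^3}|r|\cdot R^2/|r|=\tau(b_1^3)R^2$. The sum of $\tau(b_1^3)$ over these quadruples is $\lesssim R^2$. This proves the claim.

\smallskip
Apply Lemma~\ref{lem:spectral} with $\lambda=R$ and $F=\beta\circ g$. For each $h$, we have $\sum_g\|\alpha\circ g\|_2\|\beta\circ g\|_2\ll\sqrt{WN}$. So the first term of the lemma contributes $O(x^{2/3}Y^{-1/2})$. Next, $\|\alpha\circ g\|_2\lesssim\sqrt{T'}$. So $(D_{j_0})$ makes the second term negligible compared with
$$R\sqrt{T'/T}\,(C/R)N=x^{2/3}.$$

\medskip
(b) Let $j\ge j_0$. Then $T_j\ge(N/W)^2\ge x^{4\eps}\ge P^{12}$. Assume $(D_{j+1})$, and write $h\in\cH_j$ as $p^3h'$ with $h'\in\cH_{j+1}$. We need only those $g$ whose lattice meets the support of $\beta$. For these, $g\fo^2+h'\fo^2$ is an $h'$-lattice. By~\eqref{eq:round}, we may assume that it is $L'$-round, at a cost $\lesssim H_j^{1/3}N/L'^2$. Fix $L'$, and choose a basis $g'\in\cG(h',L')$ for each round lattice. Then $g=g'\gamma$ with $\gamma\in\cG(p^3,\ell^{O(1)})$.

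We may assume that $\varphi_e$ is supported on $z\prec\sqrt{T_j}$. Let $\bM_e$ now be the matrix with rows indexed by the $\lesssim P^4$ pairs $(p,\gamma)$, defined as follows. The row $(p,\gamma)$ has the entry $\varphi_e(z)$ in the column $\gamma z$ whenever $p\nmid\gamma z$, and zeros elsewhere. Since $\beta\circ g'$ vanishes on multiples of $p$, the sum in $(D_j)$ is
$$\lesssim P^2\sum_{h'}\sum_{g'}\|\bM_e(\beta\circ g')\|_2.$$

Let $\bD$ be the part of $\bM_e\bM_e^*$ with $p=p'$, and $\bK$ the rest. Two rows with the same $p$ overlap only if their lattices coincide. Hence $\|\bD\|\lesssim T_j$. If $p\ne p'$, then $\gamma\fo^2\cap\gamma'\fo^2$ has index $\asymp P^6$ and contains $(pp')^3\fo^2$. As $\sqrt{T_{j+1}}\ge P^6$, the corresponding entry is $\lesssim T_{j+1}/P^6=T_j/P^3$. Hence $\|\bK\|_{HS}\lesssim PT_j$.

Apply Lemma~\ref{lem:spectral} with $\lambda^2=PT_j$. Note that $P^2\lambda=P\sqrt{T_{j+1}}$. The first term contributes $\lesssim Y^{-1/2}PH_{j+1}^{1/3}N=Y^{-1/2}H_j^{1/3}N$. The second is negligible by $(D_{j+1})$. This proves $(D_j)$.

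Now take the least $j\ge j_0$ with $T_j\ge UP$. It exists, as $T_J=N/E^3$. From now on $T=T_j$ and $H=H_j$. We have $T\lesssim\max(x^{2-4t},UP^4)$, and so $H\gtrsim\min(x^{3t-1},V/P^4)$. With $r=1-s-t$, so that $U=x^r$, the definition of $\cT_\eps$ gives
$$2r-(2-4t)>2\eps,\qquad 3t-1-\tfrac32r>\tfrac32\eps,\qquad s-\tfrac32r>2\eps.$$
Since $P,E\ll x^{1/2J}$ and $J$ is large, it follows that
\begin{equation}\label{eq:scale}
UP\le T\le U^2/P,\qquad G:=H^{4/3}/E\ge U^2.
\end{equation}
It remains to prove $(D_j)$ under~\eqref{eq:scale}.

\medskip
(c) Fix $e$ and write $\varphi=\varphi_e$, supported on $z\prec\sqrt T$. There are $\lesssim G$ matrices $g$ with this $e$. Put $Z=\sqrt{T/U}$, so that $P\le Z^2\le\sqrt{T/P}\le U$.

Let $Y$ be a parameter, which will be the last one fixed in this step. Tile $K_S^2$ by translates of the product of a cube of side $T^{1/2n}Y^{-2}$ at the infinite places and the subgroups $\{|\cdot|_\sigma\le Y^{-2}\}$ at the places in $S$. For $\theta\in K^2/\fo^2$, let $m_\theta$ be its denominator. On each tile, let $\varphi^\sharp$ be the orthogonal projection of $\varphi$ onto the span of the characters $\psi(\theta\cdot z)$ with $|m_\theta|\le Y$. Put $\varphi^\flat=\varphi-\varphi^\sharp$. Then $\varphi^\flat$ is supported on $z\prec\sqrt T$, and $\|\varphi^\flat\|_2^2\lesssim T$.

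We show that, for any $B$, a suitable choice of $Y$ gives
$$\Sigma^\flat:=\sum_g\epsilon_g\sum_z\varphi^\flat(z)\beta(gz)\ll GT\ell^{-B}$$
for all $|\epsilon_g|\le1$. Expand $\beta=\beta_1*\beta_2$. By Lemma~\ref{lem:lattice} and Cauchy's inequality, the terms where $\Lambda_h(v)$ is not $L'$-round contribute $\lesssim GT/L'$. Fix $L'$, and choose a basis $f\in\cG(h,L')$ for each remaining lattice $\Lambda_h(v)$. Then $v=fy$ with $y\approx Z$ primitive.

View $u$ as the matrix of multiplication by $u$. If $uv\in g\fo^2$, then $g\fo^2=\Lambda_h(uv)\supset u\Lambda_h(v)$. So $uv\in g\fo^2$ if and only if $\gamma=g^{-1}uf$ is integral, and then $z=\gamma y$. We have $\gamma\prec\sqrt U$ and $\det\gamma=\Nm u$. Cauchy's inequality in $(f,y)$ bounds the square of the remaining sum by
\begin{equation}\label{eq:cauchy}
\lesssim GZ^2\sum_{u,\gamma,u',\gamma'}\mathsf{r}(u,\gamma,u',\gamma')\,|\Psi(\gamma,\gamma')|,
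\end{equation}
where $\Psi(\gamma,\gamma')=\sum_y\varphi^\flat(\gamma y)\overline{\varphi^\flat(\gamma'y)}$. Here $\mathsf{r}$ counts the pairs $(h,f)$ for which $uf\gamma^{-1}$ and $u'f\gamma'^{-1}$ lie in $\cG(h,L)$.

\smallskip
\noindent{\bf Claim:} $\sum\mathsf{r}^2\lesssim G^2$.

\smallskip
Let $f=(\omega_1,\omega_2)$ and $\tilde f=(\tilde\omega_1,\tilde\omega_2)$ be counted by the same $\mathsf{r}$, their columns being viewed in $\fO$. Both $f\adj\gamma$ and $\tilde f\adj\gamma$ are divisible by $\bar u$, while $\adj\gamma$ is non-zero modulo the prime $\Nm u$. So $\bar u$ divides $\omega=\omega_1\tilde\omega_2-\omega_2\tilde\omega_1$. Likewise $\bar u'\mid\omega$.

If $\omega\ne0$, this leaves $O(1)$ choices of $(u,u')$ for each $(f,\tilde f)$, since $U\ge x^{3\eps}$. If $\omega=0$, then $\tilde f$ is a unit multiple of $f$, because each pair of columns generates the unit ideal of $\fO$. This leaves $\lesssim G$ pairs $(f,\tilde f)$, each with $O(U^2)$ choices of $(u,u')$. Finally, $f$ and $u$ determine the lattice $g\fo^2$, and hence leave $\lesssim1$ choices for $\gamma$. So $\sum\mathsf{r}^2\lesssim G^2+GU^2$, and the claim follows from~\eqref{eq:scale}.

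\smallskip
Choose a rescaled Schwartz function $\Omega\ge0$ on $2\times2$ matrices over $K_S$ which is at least $1$ on our range of $\gamma$. We can arrange that $\widehat\Omega$ is supported on matrices $\prec1/\sqrt U$, and that $\int|\widehat\Omega|\ll1$. Then
$$\sum_{\gamma,\gamma'}|\Psi(\gamma,\gamma')|^2\le\sum_{y_1,y_2}|I(y_1,y_2)|^2,\qquad I(y_1,y_2)=\sum_\gamma\Omega(\gamma)\varphi^\flat(\gamma y_1)\overline{\varphi^\flat(\gamma y_2)}.$$
For given $y$ and $z$, the $\gamma$ with $\gamma y=z$ have total weight $\lesssim U/Z^2$. Hence $|I|\lesssim TU/Z^2=U^2$. Each $\gamma$ determines $u$ up to $O(1)$ choices. So, by the claim,~\eqref{eq:cauchy} is
$$\lesssim G^2Z^2U\Big(\sum|I|\Big)^{1/2}=G^2T\Big(\sum|I|\Big)^{1/2}.$$
We must therefore save an arbitrary power of $\ell$ over the bound $T^2$ for $\sum|I|$.

Put $\Delta=[y_1,y_2]\prec Z^2$. Each value of $\Delta$ arises from $\lesssim Z^2$ pairs. Let $Y_1$ be a parameter. All but $\lesssim Z^2/Y_1$ values of $\Delta$ are non-zero and satisfy $\|\Delta^{-1}\|_{Z^{-2}}\le Y_1$. The exceptions contribute $\lesssim T^2/Y_1$ to $\sum|I|$. Fix $Y_1$.

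For the other pairs, write $y_2\equiv\kappa y_1\bmod\Delta$, with $\kappa$ invertible modulo $\Delta$. The map $\gamma\mapsto(\gamma y_1,\gamma y_2)$ is a bijection onto the pairs with $z_2\equiv\kappa z_1\bmod\Delta$, as one sees by comparing indices. Fourier inversion writes $\Omega(\gamma)$ as an average of phases $\psi(\zeta_1\cdot z_1+\zeta_2\cdot z_2)$, where $\zeta_i\prec1/(Z\sqrt U)=1/\sqrt T$. Set
$$\varphi^*(\theta)=\sup_{\zeta\prec1/\sqrt T}\Big|\sum_z\varphi^\flat(z)\psi((\theta+\zeta)\cdot z)\Big|.$$
By Cauchy's inequality and Parseval's identity modulo $\Delta$, we get $|I|\lesssim Z^{-4}\sum_{m_\theta\mid\Delta}\varphi^*(\theta)^2$. So these pairs contribute
\begin{equation}\label{eq:theta}
\lesssim\sum_{|m_\theta|\lesssim Z^2}\varphi^*(\theta)^2/|m_\theta|.
\end{equation}

If $|m_\theta|\le Y$, then $\varphi^\flat(z)\psi(\theta\cdot z)$ sums to zero on each tile, while $\psi(\zeta\cdot z)$ varies there by $\lesssim Y^{-2}$. So $\varphi^*(\theta)\lesssim T/Y^2$, and these $\theta$ contribute $\lesssim T^2/Y^2$.

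Now consider $|m_\theta|\asymp X\ge Y$. We count such $\theta$ in a translate of the box $\{\zeta\prec1/\sqrt T\}$. Since $X\lesssim\sqrt{T/P}$, there is at most one for each denominator. One coordinate of $\theta$ has a denominator $r\mid m_\theta$ with $|r|\gg\sqrt X$. Distinct fractions with $|r|\asymp X_1$ differ by an element of modulus $\gg X_1^{-2}$. So there are $\lesssim1+X_1^2/\sqrt T$ choices for that coordinate, and then $O(X/X_1)$ choices for $m_\theta$. Summing over dyadic $X_1$, the count is $\lesssim\sqrt X+X^2/\sqrt T$.

By~\eqref{eq:LS}, this range contributes
$$\lesssim T^2(X^{-1/2}+X/\sqrt T)\lesssim T^2(Y^{-1/2}+P^{-1/2})$$
to~\eqref{eq:theta}. Taking $Y$ large gives the required bound for $\Sigma^\flat$, uniformly in $e$. Fix $Y$. Summing over $e$ is acceptable, because $EGT=H^{1/3}N$.

\medskip
(d) The characters used to define $\varphi^\sharp$ are orthogonal on each tile, up to a power saving. So $\varphi^\sharp$ is a combination, with coefficients $\lesssim1$, of the indicator functions of $\lesssim1$ sets of the form $\{z\text{ in a tile},\ z\equiv a\bmod m\}$ with $|m|\le Y$.

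Split the supports of $\beta_1$ and $\beta_2$ into small cells. For each $g$, the cells of $u$ and $v$ decide whether $g^{-1}(uv)$ lies in a given tile, except for points close to its boundary. Their proportion can be made smaller than any given power of $1/\ell$. We may therefore drop the tiles, and assume that each $\beta_i$ is supported on one cell.

The support of $\beta$ is prime to $mh$. If $\xi_0=gz_0$ lies in it, then the condition $z\equiv z_0\bmod m$ says that $gz\in\xi_0(1+m\fo)+mh\fO$. This specifies one class in the quotient $\mathbb{G}_h$ of $(\fO/mh)^\times$ by the invertible classes of $1+m\fo$. We have $\#\mathbb{G}_h\lesssim H$, and each class arises $\lesssim1$ times. By Cauchy's inequality and Parseval's identity, it suffices to show that, for each $m$,
\begin{equation}\label{eq:chars}
\sum_{h\in\cH_j}\Big(\sum_{\chi\in\widehat{\mathbb{G}}_h}|\widehat\beta_1(\chi)\widehat\beta_2(\chi)|^2\Big)^{1/2}
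\end{equation}
is negligible compared with $H^{1/3}N$. Here $\widehat\beta_i(\chi)=\sum\beta_i(\xi)\chi(\xi)$.

Elements of one class lie in one $h$-lattice, and $V\ge H$ by~\eqref{eq:scale}. So Lemma~\ref{lem:lattice}(b) gives $\sum_\chi|\widehat\beta_2(\chi)|^2\lesssim V^2$. Hence each $h$ contributes $\lesssim N$ to~\eqref{eq:chars}. For a parameter $Y_2$, the characters with $|\widehat\beta_1(\chi)|\le U/Y_2$ contribute $\lesssim H^{1/3}N/Y_2$. Fix $Y_2$.

Let $\mathcal{X}$ be the set of primitive characters, with conductor of norm at most $x^2$, for which $|\widehat\beta_1(\chi)|>U/Y_2$. Take $k=O(1)$ such that $U^k$ exceeds a large fixed power of $x$. The $k$-fold convolution of $\beta_1$ is bounded, and is supported in a box with $\asymp U^k$ points. On this box, the Gram matrix of the characters in $\mathcal{X}$ has norm $O(U^k)$, by periodicity. Bessel's inequality gives $\#\mathcal{X}\,(U/Y_2)^{2k}\ll U^{2k}$. Thus $\#\mathcal{X}\lesssim1$.

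For $\chi\in\mathcal{X}$, let $q_\chi$ generate the intersection of its conductor with $\fo$. If $\chi$ induces a character of $\mathbb{G}_h$, then $q_\chi\mid mh$. Let $Y_3$ be a parameter. If $|q_\chi|>Y_3$, then $e\,p_{j+1}\cdots p_J$ must lie in a fixed ideal of norm at least $(Y_3/|m|)^{1/3}$. All such $h$ together contribute $\lesssim H^{1/3}N/Y_3^{1/3}$. Fix $Y_3$. For the remaining $\chi\in\mathcal{X}$, the sum $\widehat\beta_2(\chi)$ is negligible compared with $V$, by (SW). This proves $(D_j)$, and the theorem.
\end{proof}

\section{\bf Prime values of $a^2-dc^6$}\label{sec:primes}

\begin{thm}\label{thm:primes}
Let $K$, $d$ and $S$ be as in Section~\ref{sec:lattices}, and let $\mathcal{U}\subset K_S$ be open and non-empty. Then there is a constant $B$ with the following property. For all large $x$, at least $x^{2/3}(\log x)^{-B}$ prime ideals of $\fo$ of norm at most $x$ have a generator $a^2-dc^6$, where $a,c\in\fo$, the element $c$ is a square in $K_S^\times$, and $a/c^3\in\mathcal{U}$.
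\end{thm}

\begin{proof}
Take $\Phi$ supported in $\mathcal{U}$. We choose $\delta>0$ small, then $\eps>0$ small in terms of $\delta$, and then $J$ as in Theorem~\ref{thm:tri}. For $r\ge1$, define a measure on $\mathbb{R}^r$ as follows. For each $\pi$, and each ordered factorisation of the ideal $(\Nm\pi)$ into $r$ distinct primes of norms $x^{t_1},\dots,x^{t_r}>x^\delta$, place the mass $\rho(\pi)/(r!\,\Xi)$ at $(t_1,\dots,t_r)$.

By~\eqref{eq:FL}, these measures have total mass $O(1/\delta)$. Let $\sm=(\sm_r)_r$ be any weak limit as $x\to\infty$. It is supported where $t_i\ge\delta$ and $\sum t_i=1$. We identify $\sm_1$ with its mass. Each prime ideal arises from $O(1)$ elements $\pi$, and $\Xi\gtrsim x^{2/3}$. So, after rescaling $x$ by a constant, it suffices to prove that $\sm_1\ge1/12$.

The same construction for the rational integers in $(x,2x]$, normalised by $x/\ell$, gives
$$\sm_r^0=\frac{dt_1\cdots dt_{r-1}}{r!\,t_1\cdots t_r},\qquad\sm_1^0=1.$$
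We compare $\sm$ with $\sm^0$. For a set of indices $I$, write $t_I=\sum_{i\in I}t_i$.

\medskip
(a) \emph{Bounded marginals.} By Chebotarev's theorem, the masses $\sg(p)$ placed at $(\log|p|)/\ell$ converge to $dt/t$. So~\eqref{eq:FL} shows that the marginal of $\sm_r$ in the variables $(t_i)_{i\in I}$ has density $O_\delta(1)$ on the region $t_I\le3/5$. In this region, the $\eps$-neighbourhood of a hyperplane therefore has mass $O_\delta(\eps)$, and the hyperplane has mass zero. The constants do not depend on $J$. The same holds for $\sm^0$.

\medskip
(b) \emph{A linear relation.} Put
$$\mathsf{H}(t)=\sum_{I:\ t_I<1/2}(-1)^{\#I}.$$
This corresponds to the sum of $\mu(q)$ over the divisors with $|q|\le\sqrt x$. By Lemma~\ref{lem:squares} and~\eqref{eq:FL}, with $D=x^{1/8}$,
$$\int\mathsf{H}\,d\sm=\frac{e^{-\gamma_0}}\delta\lim_{x\to\infty}\sum_q\mu(q)\sg(q)+O(\delta^{-2}e^{-1/8\delta}),$$
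where $q$ is $x^\delta$-rough and $|q|\le\sqrt x$. The limit depends only on the measure $dt/t$. So it is the same for the rational integers, and
\begin{equation}\label{eq:linear}
\int\mathsf{H}\,d(\sm-\sm^0)=O(\delta^{-2}e^{-1/8\delta}).
\end{equation}

\medskip
(c) \emph{The trilinear region.} Let $\cR$ be the set of tuples whose indices can be partitioned as $\{i\}\cup I\cup I'$ with $(t_I,t_{I'})\in\cT$. Define $\cR_\eps$ in the same way, using $\cT_\eps$. We claim that $\sm=\sm^0$ on $\cR_\eps$.

By (a), it suffices to test against products $\prod\phi_k(t_k)$ of smooth functions with small supports, near a point of $\cR_\eps$ with all $t_k>\delta$. For good $v$, let $F(v)$ be the sum of $\prod_{k\in I}\phi_k(t_k)$ over the factorisations of $(\Nm v)$ into primes indexed by $I$. Let $\kappa$ be the density of the convolution of the measures $\phi_k(t)\,dt/t$, for $k\in I$. For good $v$, put
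$$F^\sharp(v)=\frac1{\ell\,\Theta}\,\kappa\Big(\frac{\log|\Nm v|}\ell\Big).$$

Both functions are bounded. By the prime ideal theorem, both have density $\ell^{-1}\kappa((\log X)/\ell)$ on the ideals of norm near $X$, up to a negligible error. Both are equidistributed in the sense of Section~\ref{sec:SW}; for $F$, apply Mitsui's theorem to one prime factor. Hence $F-F^\sharp$ satisfies (SW).

Use a smooth partition of unity on $M_S^\times$ to localise the norms and choose generators. Theorem~\ref{thm:tri} then lets us replace $F$ by $F^\sharp$ in the sum defining $\int\prod\phi_k\,d\sm_r$. The primes with indices outside $I$ have a product $q$ with $|q|\le x^{2/3-\eps}$. So~\eqref{eq:FL}, with $z=z_0$, evaluates the new sum as
$$\frac{\rho_0\mathsf{V}(z_0)}{r!\,\Xi\,\ell\,\Theta}\int\kappa\Big(1-\sum_{k\notin I}t_k\Big)\prod_{k\notin I}\phi_k(t_k)\frac{dt_k}{t_k}+o(1).$$
The factor in front tends to $1/r!$, which proves the claim.

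On $\cR$ we have $t_{I'}>5/12$, and so $t_i+t_I<7/12$. By (a), the set $\cR\setminus\cR_\eps$ has mass $O_\delta(\eps)$ for both measures.

\medskip
(d) \emph{The remaining tuples.} Let $r\ge2$, order the coordinates increasingly, and ignore the null sets from (a).

Suppose that $t_1<1/6$ and $\mathsf{H}(t)\ne0$. Pair each set $I\not\ni1$ with $I\cup\{1\}$. Some $I$ must satisfy $t_I<1/2<t_I+t_1$. The set $I'$ of the remaining indices satisfies the same inequalities, and we may assume that $t_I<t_{I'}$. Then $t_I>1/3$ and $t_I+3t_{I'}>2(1-t_1)>5/3$. So $t\in\cR$.

If $r$ is even, then $\mathsf{H}=0$, as one sees by pairing $I$ with its complement. So only two cases with $\mathsf{H}\ne0$ remain outside $\cR$, both with $t_1>1/6$.

\smallskip
\emph{Case $r=3$.} Here $t_3<1/2$ and $\mathsf{H}=-2$. In the $(t_1,t_3)$-plane, these tuples form the quadrilateral with vertices
$$(\tfrac16,\tfrac5{12}),\quad(\tfrac16,\tfrac12),\quad(\tfrac14,\tfrac12),\quad(\tfrac13,\tfrac13),$$
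of area $1/72$. Those with $(t_2,t_3)\in\cT$ form the triangle with vertices $(\frac16,\frac5{12})$, $(\frac16,\frac12)$ and $(\frac29,\frac49)$, of area $1/432$. Also $t_1t_2t_3\ge1/36$ on the quadrilateral. So the tuples outside $\cR$ have $\sm^0$-mass at most $36\cdot5/432=5/12$.

\smallskip
\emph{Case $r=5$.} Every sum of three coordinates exceeds $1/2$, so $\mathsf{H}=1-5+10=6$. Since $(t_2+t_3,t_4+t_5)\notin\cT$, we have
$$t_1\le t_2\le t_3,\qquad t_1+t_2+3t_3\le1,\qquad3t_1+2t_2+2t_3\ge4/3.$$
This is the simplex with vertices
$$(\tfrac15,\tfrac15,\tfrac15),\quad(\tfrac4{21},\tfrac4{21},\tfrac4{21}),\quad(\tfrac2{11},\tfrac2{11},\tfrac7{33}),\quad(\tfrac16,\tfrac5{24},\tfrac5{24}),$$
of volume $1/498960$. On it, $t_1t_2t_3\ge1/216$ and $t_1+t_2+t_3\le3/5$. Apply~\eqref{eq:UB} to the product of the three smallest primes, with $D=x^{1/15-\eta}$, and let $\eta\to0$. These tuples have $\sm$-mass at most $30\cdot216/498960=1/77$.

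\smallskip
Finally, $\mathsf{H}=1$ for $r=1$, and both measures are non-negative. So~\eqref{eq:linear} gives
$$\sm_1\ge1-2\cdot\frac5{12}-\frac6{77}-O(\delta^{-2}e^{-1/8\delta})-O_\delta(\eps).$$
The main term is $41/462>1/12$. Choosing $\delta$, and then $\eps$, small enough completes the proof.
\end{proof}

\section{\bf Application to Bianchi forms and paramodularity}\label{sec:app}

We can now prove Conjecture~\ref{conj}, in the following stronger form.

\begin{thm}\label{thm:bianchi}
Let $K$ be an imaginary quadratic field. There is a constant $B$ such that, for all large $x$, at least $x^{2/3}(\log x)^{-B}$ primes $\p$ of degree one and norm at most $x$ are levels of genuine Bianchi newforms of weight $2$, with trivial central character and rational Hecke eigenvalues. For these primes, $H^1_{cusp}(\Gamma_0(\p),\C)\ne0$.
\end{thm}

\begin{thm}\label{thm:para}
Let $D$ be the discriminant of a quadratic field. For infinitely many primes $p$, there are an abelian surface $\mathcal{A}/\Q$ of conductor $D^2p$ with $\End_\Q(\mathcal{A})=\Z$, and a Siegel newform $g$ of genus $2$, weight $2$ and paramodular level $D^2p$, such that $L(\mathcal{A},s)=L(g,s)$.
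\end{thm}

Both follow from our main result on elliptic curves.

\begin{thm}\label{thm:curves}
Let $K$ be a number field, and $S_0$ a finite set of finite places. For each $\sigma\in S_0$, let $\mathcal{W}_\sigma$ be a non-empty open set of non-singular equations $y^2=x^3+a_4x+a_6$ over $K_\sigma$. There is a constant $B$ such that, for all large $x$, at least $x^{2/3}(\log x)^{-B}$ primes $\p$ of degree one and norm at most $x$ admit an elliptic curve $E/K$ with the following properties:
\begin{enumerate}
\item[(a)] for each $\sigma\in S_0$, the curve $E/K_\sigma$ has an equation in $\mathcal{W}_\sigma$;
\item[(b)] $E$ has multiplicative reduction of type $\mathrm{I}_1$ at $\p$;
\item[(c)] $E$ has good reduction outside $S_0\cup\{\p\}$.
\end{enumerate}
In particular, taking $S_0=\emptyset$, there are infinitely many elliptic curves of prime conductor over $K$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
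Good reduction is an open condition. So we may enlarge $S_0$ to contain the places above $6$, prescribing good reduction at the new places. By the Chinese remainder theorem, choose $A\in K$, integral outside $S_0$, such that
$$\mathcal{U}_\sigma=\{t:\ (A,t)\in\mathcal{W}_\sigma\}$$
is non-empty for all $\sigma\in S_0$. We also require $A$ to have odd valuation at some place outside $S_0$. Then $d=-4A^3/27$ is not a square.

Choose $S\supset S_0$ as in Section~\ref{sec:lattices}. For $\sigma\in S\setminus S_0$, let $\mathcal{U}_\sigma$ be the set of integral $t$ such that $4A^3+27t^2$ is a unit. It is non-empty, as the residue characteristic is at least $5$. Put $\mathcal{U}_\sigma=K_\sigma$ at the infinite places, and apply Theorem~\ref{thm:primes} to $\mathcal{U}=\prod\mathcal{U}_\sigma$. Discard the $O(\sqrt x)$ primes of degree greater than one.

For each remaining prime $\p=(a^2-dc^6)$, consider
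$$E:\ y^2=x^3+Ac^2x+a,\qquad\Delta=-432(a^2-dc^6).$$
Outside $S$, this equation is integral and its discriminant generates $\p$. At $\sigma\in S$, the element $c$ is a square. So $E/K_\sigma$ is isomorphic to $y^2=x^3+Ax+a/c^3$, where $a/c^3\in\mathcal{U}_\sigma$. This gives (a), (b) and (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bianchi}]
Modularity of all elliptic curves over $K$ is the subject of the preprint~\cite{OAI}. We need only the following criterion of Caraiani and Newton~\cite[Corollary 6.1.1]{CN}. A curve $E/K$ is modular if $E[5]$ is absolutely irreducible over $K(\zeta_5)$ and is decomposed generic. The latter means that there is a prime $l\ne5$, split in $K$, above which $E[5]$ is unramified and the ratio of the Frobenius eigenvalues is not $l^{\pm1}$.

Choose two primes $l,l'\equiv1\bmod5$ which split in $K$. In Theorem~\ref{thm:curves}, prescribe good reduction with trace $0$ above $l$, and with trace $1$ above $l'$. The Frobenius elements fix $\zeta_5$, and their polynomials modulo $5$ are $X^2+1$ and $X^2-X+1$. The first has roots $\pm2$, so $E[5]$ is decomposed generic. The second is irreducible over $\F_5$, so the two elements have no common eigenvector. Hence $E$ is modular.

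The curve $E$ has conductor $\p$, so it does not have CM. It therefore corresponds to a cuspidal representation $\Pi$ of weight $2$, with trivial central character and rational Hecke eigenvalues. By Varma~\cite{Var}, each local parameter of $\Pi$ has the same semisimplification as that of $E$, and monodromy at least as large. At a good prime, Hasse's bound excludes non-zero monodromy. Thus $\Pi$ is an unramified twist of Steinberg at $\p$, and is unramified elsewhere. It is tempered and has level $\p$.

A CM form has no Steinberg component. A twist of a base change which is Steinberg at $\p$ is a twist of Steinberg at $\bar\p\ne\p$ as well. So $\Pi$ is genuine. The last assertion follows from the Eichler--Shimura isomorphism of Harder~\cite{Har}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:para}]
Let $K=\Q(\sqrt D)$. Take a modular curve $E/K$ whose conductor is a split prime $\p$, of norm $p$. If $D<0$, we have just constructed infinitely many. If $D>0$, use Theorem~\ref{thm:curves} and the modularity of all elliptic curves over real quadratic fields~\cite{FLS}.

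The surface $\mathcal{A}=\mathrm{Res}_{K/\Q}E$ has conductor $D^2p$. The curve $E$ and its conjugate have different conductors, so they are not isogenous. Hence $\End_\Q(\mathcal{A})=\Z$.

The representation attached to $E$ is tempered, cuspidal, of weight $2$ and trivial central character, and is not Galois-invariant. By~\cite[Theorem 4.1]{BDPS} for $D<0$, and by~\cite{JLR} for $D>0$, such a representation of level $\p$ lifts to a paramodular newform of weight $2$ and level $D^2p$ with the same $L$-function. This is $L(E/K,s)=L(\mathcal{A},s)$.
\end{proof}

\begin{rem}\rm
We close with two comments.
\begin{enumerate}
\item[(a)] By Tate's algorithm, the conductor exponent is locally constant on Weierstrass equations. Let $\mathfrak{n}$ be any ideal whose exponents are local conductor exponents of elliptic curves, for instance any squarefree ideal. Theorem~\ref{thm:curves} gives curves of conductor $\mathfrak{n}\p$ for infinitely many $\p$.
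\item[(b)] Our exponent $2/3$ falls short of the expected $5/6$, and the threshold for $x$ is ineffective because of Siegel's theorem. The method does not produce abelian surfaces of prime conductor over $\Q$.
\end{enumerate}
\end{rem}

\end{document}
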